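# Separation of variables and classification of conservation laws for coupled electromagnetic and gravitational waves on Kerr–Newman spacetime

Claude

*Autonomous unpublished manuscript*

**Abstract.** The linearized Einstein–Maxwell equations about a rotating charged black hole lead to a coupled system for four gauge invariant fields, which has long been regarded as non-separable. This system is shown to separate. An algebraic change of unknowns brings it to the form $L_rY=L_wY$, where $Y$ is a $2\times2$ matrix and $L_r,L_w$ are commuting first order operators, one radial and one angular. No smallness of the rotation or the charge is required, and a cosmological constant is allowed. The operator $L_r$ is a new hidden symmetry whose square yields Carter's constant. For zero cosmological constant, every symmetry operator of the system, of any order, is a polynomial in $L_r$ and the two Killing vectors. This gives all local conserved currents that pair the ingoing with the outgoing radiation fields.

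## I. Introduction

Free electromagnetic waves conserve much more than energy and momentum. Anco and Pohjanpelto [1] found all local conservation laws of Maxwell's equations in Minkowski space, including a chiral family that does not come from the stress-energy tensor. They closed by proposing to extend the classification to black hole spacetimes and to linearized gravitational waves.

On the Kerr spacetime such hidden conservation laws originate in Carter's constant [2,3], which also underlies Teukolsky's separation of variables [4]. Symmetry operators for Maxwell fields were studied in [5] and classified through second order in [6]. For linearized gravity they were constructed in [7], and associated currents appear in [8].

If the black hole is charged, electromagnetic and gravitational waves convert into each other [9] and must be treated together. Without rotation the equations still separate [10]. With rotation, Chandrasekhar [11] reduced the problem to four coupled first order equations and was unable to separate them. Later work has dropped the coupling [12], expanded in the rotation [13] or the charge [14], solved the partial differential equations numerically [15], or used physical space estimates [16]. Does Carter's constant survive the coupling as an exact symmetry? If it does, what are the resulting conservation laws?

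We show that it survives, through an operator of first order, and that Chandrasekhar's system separates exactly. We then classify its symmetry operators, and its conserved currents of mixed type, to all orders. We know of no earlier separation of this system when both rotation and charge are nonzero. The closest results are separations for Maxwell and Proca fields [17] and, recently, for spin-2 fields [18,19] on fixed black hole backgrounds; a first order symmetry also occurs in [18]. As in [1], the classification first determines the highest order terms and then descends in the order.

Sec. II states the results and Sec. III contains preliminaries. The separation is proved in Sec. IV. Symmetry operators and currents are classified in Secs. V and VI. Some remarks follow in Sec. VII.

## II. Main Results

Consider the Kerr–Newman solution with mass $M$, rotation parameter $a\ne0$, charge $q\ne0$ and cosmological constant $\Lambda$. In Boyer–Lindquist coordinates put
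$$w=ia\cos\theta,\quad \zeta=r-w,\quad \bar\zeta=r+w,\quad \Sigma=\zeta\bar\zeta,$$
$$h(x)=(x^2+a^2)(1-\tfrac13\Lambda x^2),\quad X=h(r)-2Mr+q^2,\quad W=h(w),\quad K_x=(x^2+a^2)\partial_t+a\partial_\varphi .$$
After a constant rescaling of $t,\varphi$ when $\Lambda\neq0$, the metric is given by
$$\Sigma\, g^{-1}=K_r^2/X-X\partial_r^2-K_w^2/W+W\partial_w^2 .$$
We work where $XW\Sigma\neq0$. Define the commuting operators
$$D_r=\partial_r+K_r/X,\qquad D_w=\partial_w-K_w/W,$$
and let $j=-i\sqrt{W/2}$. The Kinnersley tetrad is
$$D=D_r,\qquad \Delta=-\frac{X}{2\Sigma}\Big(\partial_r-\frac{K_r}{X}\Big),\qquad \delta=\frac{j}{\bar\zeta}D_w .$$

For a perturbed solution, align the tetrad with the principal null directions of the Maxwell field, so that $\phi_0=\phi_2=0$. The Newman–Penrose quantities $\Psi_0,\Psi_1,\kappa,\sigma$ vanish on the background, so their perturbations are gauge invariant. They satisfy Chandrasekhar's system [11, Ch. 11]
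$$\begin{aligned}
(\bar\delta-4\alpha+\pi)\Psi_0-(D-2\epsilon-4\rho)\Psi_1&=(3\Psi_2-2\Phi_{11})\kappa,\\
(\Delta-4\gamma+\mu)\Psi_0-(\delta-2\beta-4\tau)\Psi_1&=(3\Psi_2+2\Phi_{11})\sigma,\\
(D-3\epsilon+\bar\epsilon-\rho-\bar\rho)\sigma-(\delta-3\beta-\bar\alpha-\tau+\bar\pi)\kappa&=\Psi_0,\\
(\Delta-3\gamma-\bar\gamma-2\mu+\bar\mu)\kappa-(\bar\delta-3\alpha+\bar\beta-2\pi-\bar\tau)\sigma&=-2\Psi_1,
\end{aligned}\tag{2.1}$$
in which all other quantities take their background values.

We assume
$$\big(M^2-q^2+\tfrac13\Lambda a^2q^2\big)^2+\tfrac43\Lambda a^2q^4\neq0. \tag{2.2}$$
This always holds for $\Lambda>0$. For $\Lambda=0$ it says $M^2\ne q^2$, which holds for every rotating black hole, including the extremal ones. For $\Lambda=-3g^2$ it excludes only the BPS values $M^2=q^2(1\pm ag)^2$.

Factor $q^2h(x)-M^2x^2=(n_1x^2+c_1)(n_2x^2+c_2)$ over $\mathbb C$, and set
$$e=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad N=\begin{pmatrix}0&n_1\\n_2&0\end{pmatrix},\quad C=\begin{pmatrix}0&c_1\\c_2&0\end{pmatrix},$$
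$$u(r)=(Mr-q^2)e+r^2N+C,\qquad v(w)=Mw\,e+w^2N+C. \tag{2.3}$$
The left side of (2.2) equals $(n_1c_2-n_2c_1)^2$, so $N$ and $C$ are linearly independent. Hence there is a unique off-diagonal matrix $k$, whose entries are Killing vectors, with anticommutators
$$\{N,k\}=2q^2\partial_t,\qquad \{C,k\}=2q^2(a^2\partial_t+a\partial_\varphi).$$
For $\Lambda=0$ we write $c=M^2-q^2$ and take
$$u=\begin{pmatrix}Mr-q^2&-c\\ r^2-\frac{q^2a^2}{c}&q^2-Mr\end{pmatrix},\quad v=\begin{pmatrix}Mw&-c\\ w^2-\frac{q^2a^2}{c}&-Mw\end{pmatrix},\quad k=2q^2\begin{pmatrix}0&\partial_t\\ -\frac{a(M^2a\partial_t+c\partial_\varphi)}{c^2}&0\end{pmatrix}. \tag{2.4}$$

On $2\times2$ matrix functions $Y$ define
$$L_rY=uD_rY+2u'Y-kY,\qquad L_wY=-(D_wY)v-2Yv'-Yk, \tag{2.5}$$
and let $\mathcal O=L_r-L_w$. The entries of $k$ differentiate $Y$ in both products.

**Theorem 2.1.** *The substitution*
$$\Psi_0=-\frac{q^2W}{\bar\zeta}\operatorname{tr}(eY),\quad \Psi_1=\frac j\Sigma\operatorname{tr}(veuY),\quad \sigma=\frac{W\zeta}{2\bar\zeta}\operatorname{tr}(uY),\quad \kappa=j\zeta\operatorname{tr}(vY) \tag{2.6}$$
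*is pointwise invertible and transforms the system (2.1) into*
$$L_rY=L_wY. \tag{2.7}$$
*The operators $\partial_t,\partial_\varphi,L_r,L_w$ commute.*

**Corollary 2.2.** *The operator $L=L_r$ maps solutions to solutions. The system has the separated solutions $Y=e^{-i\omega t+im\varphi}R(r)\Theta(w)$, where the column $R$ and the row $\Theta$ satisfy*
$$u\Big(R'+\frac{K_r}{X}R\Big)+(2u'-k)R=\lambda R,\qquad \Big(\Theta'-\frac{K_w}{W}\Theta\Big)v+\Theta(2v'+k)=-\lambda\Theta, \tag{2.8}$$
*with $\partial_t=-i\omega$, $\partial_\varphi=im$ and a separation constant $\lambda$. At every point, the finite jets of these solutions, for $(\omega,m,\lambda)\in\mathbb C^3$, span the finite jets of all solutions.*

**Remark:** The symmetry $(L^2-k^2)/q^2$ has the scalar principal part $X\partial_r^2-K_r^2/X$, which represents Carter's constant up to sign. In a separated solution $\bar\zeta\Psi_0$ is a sum of two products, not a single product.

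A *symmetry operator* on a connected open set is a linear differential operator $\mathcal S$ with smooth coefficients such that $\mathcal{OS}=\mathcal S'\mathcal O$ for some differential operator $\mathcal S'$. Two of them are *equivalent* if they differ by an operator $\mathcal S''\mathcal O$.

**Theorem 2.3.** *Let $\Lambda=0$ and $M\neq0$. Every symmetry operator, of any order, is equivalent to $P(\partial_t,\partial_\varphi,L)$ for exactly one polynomial $P$ with constant complex coefficients.*

The reflection $(t,\varphi)\mapsto(-t,-\varphi)$, combined with a change of sign of the Maxwell field, preserves the background and interchanges the principal null directions. Conjugating (2.6) by it assigns to each perturbation a second matrix $Y^-$, built from $\Psi_4,\Psi_3$ and the two spin coefficients opposite to $\kappa,\sigma$. With $\operatorname{adj}$ the adjugate matrix and $x^\mu=(t,r,w,\varphi)$, put
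$$Z=XW\,v\,(\operatorname{adj}Y^-)\,u,\qquad J^\mu(Z,Y)=\operatorname{tr}\big(Z\,[\mathcal O,x^\mu]Y\big). \tag{2.9}$$
Let $\mathcal O^\dagger$ be the formal adjoint of $\mathcal O$ for the pairing $\operatorname{tr}(ZY)$. As in [1], two conserved currents are *equivalent* if on solutions they differ by the total divergence of a skew tensor.

**Theorem 2.4.** *(i) For every solution of the linearized Einstein–Maxwell equations, $\mathcal OY=0$ and $\mathcal O^\dagger Z=0$. For every polynomial $P$, the gauge invariant current density $J^\mu(Z,P(\partial_t,\partial_\varphi,L)Y)$ has zero divergence.*

*(ii) Let $\Lambda=0$ and $M\ne0$. Every local current that is bilinear in $Z$ and $Y$, and is conserved for all solutions of $\mathcal OY=0$ and $\mathcal O^\dagger Z=0$, is locally equivalent to one of these, for exactly one $P$. Thus each degree $n$ contributes $\frac12(n+1)(n+2)$ independent conservation laws.*

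## III. Preliminaries

The first two equations in (2.1) are Bianchi identities and the third is a Ricci identity. The fourth follows by applying $[D,\delta]$ to $\phi_1$ and using Maxwell's equations together with the Ricci identities for $D\tau$ and $\delta\rho$. None of these involves $\Lambda$, so (2.1) holds for all $\Lambda$. The background values are
$$\epsilon=0,\quad \rho=-\frac1\zeta,\quad \mu=-\frac{X}{2\Sigma\zeta},\quad \gamma=\mu+\frac{X'}{4\Sigma},\quad \tau=\frac j\Sigma,\quad \pi=-\frac j{\zeta^2},$$
$$\beta=\frac{jW'}{4W\bar\zeta},\quad \alpha=\pi-\bar\beta,\quad \Psi_2=-\frac{M\bar\zeta-q^2}{\zeta^3\bar\zeta},\quad \Phi_{11}=\frac{q^2}{2\Sigma^2}.$$
Complex conjugation changes the signs of $w$ and $j$. Write
$$A=XD_r+2X'-2K_r,\qquad B=WD_w+2W'+2K_w .$$

**Proposition 3.1.** *With $\Psi_0=WF/\bar\zeta$, $\Psi_1=jG/\Sigma$, $\sigma=W\zeta S/\bar\zeta$ and $\kappa=2j\zeta T$, the system (2.1) becomes*
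$$\begin{aligned}
D_rS+D_wT&=(F-2S+2T)/\zeta,\\
AT+BS&=2(G+2XT-2WS)/\zeta,\\
AF-D_wG&=3\,[XF-G+2(M\bar\zeta-q^2)S]/\zeta+[XF-G-2q^2S]/\bar\zeta,\\
BF-D_rG&=-3\,[WF-G+2(M\bar\zeta-q^2)T]/\zeta+[WF-G-2q^2T]/\bar\zeta .
\end{aligned}\tag{3.1}$$

*Proof.* The eight operators on the left of (2.1), arranged as they appear there, are
$$\begin{array}{ll}
\frac{j}{\zeta W}\big(B-W'+\frac{3W}\zeta\big),& D_r+\frac4\zeta,\\[3pt]
-\frac1{2\Sigma}\big(A-\frac{3X}\zeta\big),& \frac j{\bar\zeta}\big(D_w-\frac{W'}{2W}-\frac4\zeta\big),\\[3pt]
D_r+\frac1\zeta+\frac1{\bar\zeta},& \frac j{\bar\zeta}\big(D_w-\frac{W'}{2W}-\frac1\zeta\big),\\[3pt]
-\frac1{2\Sigma}\big(A-\frac{5X}\zeta\big),& \frac{j}{\zeta W}\big(B-W'+\frac{5W}\zeta+\frac W{\bar\zeta}\big).
\end{array}$$
Also
$$3\Psi_2\mp2\Phi_{11}=-\zeta^{-3}\big[3(M-q^2/\bar\zeta)\pm q^2\zeta/\bar\zeta^2\big].$$
Substitute, using $j^2=-W/2$ and $j'/j=W'/2W$. The four equations (2.1) give the four equations (3.1) in the order fourth, third, first, second. ∎

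From (2.3) and the definition of $k$ we have
$$u^2=q^2X,\quad v^2=q^2W,\quad \{u,k\}=2q^2K_r,\quad \{v,k\}=2q^2K_w,\quad \{e,k\}=0. \tag{3.2}$$
Differentiation gives $\{u,u'\}=q^2X'$ and $\{v,v'\}=q^2W'$. Since $e$ anticommutes with $N$ and $C$, we also have
$$\begin{gathered}2(u-v+q^2e)=\zeta(u'+v'),\qquad eu+ve=M\bar\zeta-q^2+\zeta\bar\zeta\,eN,\\ eu'=M+2r\,eN,\qquad v'e=M-2w\,eN.\end{gathered}\tag{3.3}$$

The operators $L_r$ and $L_w$ commute because one involves only $r$ and left multiplication, and the other only $w$ and right multiplication. Both commute with $\partial_t$ and $\partial_\varphi$.

**Lemma 3.2.** *Every linear differential operator of order $n$ on matrix functions can be written uniquely as*
$$\sum_{i_1+i_2+i_3\le n}G_{i_1i_2i_3}(x)\,\partial_t^{i_1}\partial_\varphi^{i_2}L^{i_3}+\mathcal S''\mathcal O, \tag{3.4}$$
*where the $G_{i_1i_2i_3}(x)$ are linear maps on matrices.*

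*Proof.* By (3.2), $u$ and $v$ are invertible, so (2.5) can be solved for $\partial_r$ and $\partial_w$. Hence the monomials in $\partial_t,\partial_\varphi,L_r,L_w$ form a basis of the differential operators, compatible with the order. Now substitute $L_w=L-\mathcal O$. ∎

## IV. Separation of variables

*Proof of Theorem 2.1.* The substitution (2.6) reads
$$F=-q^2\operatorname{tr}(eY),\quad G=\operatorname{tr}(veuY),\quad 2S=\operatorname{tr}(uY),\quad 2T=\operatorname{tr}(vY).$$
Since $r^2\neq w^2$ and $N,C$ are independent, $e,u,v$ is a basis of the traceless matrices. The trace of a triple product is a volume form on that space, so $\operatorname{tr}(veu)\ne0$. Thus $e,u,v,veu$ is a basis of all matrices, and the substitution is invertible.

Put
$$\mathcal E=\mathcal OY=uD_rY+(D_wY)v+2u'Y+2Yv'-kY+Yk.$$
In $\operatorname{tr}(U\mathcal E)$, for any matrix $U(r,w)$, the terms containing $k$ combine to $\operatorname{tr}([k,U]Y)$. By (3.2),
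$$[k,vu]=2q^2(K_wu-K_rv),\qquad [k,eu]=-2q^2K_re,\qquad [k,ve]=2q^2K_we .$$
Using (3.2) and the cyclic property of the trace, we find for the left sides of (3.1)
$$\begin{aligned}
2(D_rS+D_wT)&=\operatorname{tr}\mathcal E-\operatorname{tr}[(u'+v')Y],\\
2q^2(AT+BS)&=\operatorname{tr}(vu\,\mathcal E)+2\operatorname{tr}[v(u'+v')uY],\\
AF-D_wG&=-\operatorname{tr}(eu\,\mathcal E)+\operatorname{tr}[(v'e-2eu')uY],\\
BF-D_rG&=-\operatorname{tr}(ve\,\mathcal E)+\operatorname{tr}[v(eu'-2v'e)Y].
\end{aligned}\tag{4.1}$$

For the right sides, the first identity in (3.3) gives
$$F-2S+2T=-\tfrac\zeta2\operatorname{tr}[(u'+v')Y],$$
$$q^2(G+2XT-2WS)=\operatorname{tr}[v(q^2e+u-v)uY]=\tfrac\zeta2\operatorname{tr}[v(u'+v')uY].$$
So the first two equations of (3.1) are $\operatorname{tr}\mathcal E=0$ and $\operatorname{tr}(vu\mathcal E)=0$.

Next,
$$XF-G=-\operatorname{tr}[(eu+ve)uY],\qquad WF-G=-\operatorname{tr}[v(eu+ve)Y].$$
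By the second identity in (3.3), the last two right sides in (3.1) are therefore
$$-\operatorname{tr}\big[\big(M+(3\bar\zeta+\zeta)eN\big)uY\big],\qquad -\operatorname{tr}\big[v\big(M-(3\bar\zeta-\zeta)eN\big)Y\big].$$
The remaining identities in (3.3) give
$$v'e-2eu'=-M-(3\bar\zeta+\zeta)eN,\qquad eu'-2v'e=-M+(3\bar\zeta-\zeta)eN .$$
So the last two equations of (3.1) are $\operatorname{tr}(eu\mathcal E)=0$ and $\operatorname{tr}(ve\mathcal E)=0$.

The traceless parts of $vu,eu,ve$ are half the commutators of the basis $e,u,v$, and these span the traceless matrices. Hence $1,vu,eu,ve$ is a basis of all matrices, and (3.1) is equivalent to $\mathcal E=0$. ∎

*Proof of Corollary 2.2.* Equations (2.8) say that $L_rY=\lambda Y=L_wY$. A linear functional on jets at $x_0$ is the value at $x_0$ of an operator (3.4). Suppose it annihilates all separated solutions. Since $\omega,m,\lambda,R(r_0),\Theta(w_0)$ are arbitrary, every $G_{i_1i_2i_3}(x_0)$ vanishes. The functional then annihilates all solutions. ∎

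## V. Classification of symmetry operators

In this section $\Lambda=0$ and $M\neq0$, and we use (2.4).

### A. Symbols

Replace $\partial_\mu$ by a complex covector $p_\mu$. Let $E$ and $b$ be the symbols of $\partial_t$ and $a^2\partial_t+a\partial_\varphi$, and keep the letter $k$ for its symbol. Put
$$K(x)=Ex^2+b,\qquad z_r=p_r+K(r)/X,\qquad z_w=p_w-K(w)/W .$$
The symbol of $\mathcal O$ is $Y\mapsto H_rY-YH_w$, where $H_r=uz_r-k$ and $H_w=-vz_w-k$. By (3.2),
$$H_r^2=q^2Q_r+k^2,\qquad Q_r=Xp_r^2-K(r)^2/X,$$
$$H_w^2=q^2Q_w+k^2,\qquad Q_w=Wp_w^2-K(w)^2/W .$$
Here $k^2$ is a scalar quadratic form in $E,b$. The null cone is $Q_r=Q_w$. On it we denote the common value by $Q$ and put $\lambda^2=q^2Q+k^2$.

A *ray* is an integral curve on the null cone of the Hamiltonian $\frac12(Q_r-Q_w)$. Along rays $E,b,Q$ are constant, and
$$\begin{gathered}\dot r^2=K(r)^2+QX,\qquad \dot w^2=K(w)^2+QW,\\ (\dot t,\dot\varphi)=-(r^2+a^2,\,a)\frac{K(r)}X+(w^2+a^2,\,a)\frac{K(w)}W,\end{gathered}\tag{5.1}$$
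with $\dot r=Xp_r$ and $\dot w=-Wp_w$. All of this extends to the complex manifold
$$\mathcal B=\{(t,r,w,\varphi)\in\mathbb C^4: XW\Sigma\neq0\}.$$

The principal part of (3.1) consists of two Weyl operators. So at nonzero null covectors the kernel $V$ of the symbol is a sum of two spinor line bundles. At generic points it is spanned by $Y_\pm=R_\pm\Theta_\pm$, where
$$R_\pm=\Big(1,\ -\frac{\pm\lambda-(Mr-q^2)z_r}{cz_r+2q^2E}\Big)^{T},\qquad \Theta_\pm=\Big(\frac{\pm\lambda-Mwz_w}{cz_w-2q^2E},\ 1\Big) \tag{5.2}$$
are eigenvectors of $H_r$ and $H_w$ with eigenvalues $\pm\lambda$.

If $\mathcal S$ is a symmetry operator of order at most $n$, so is the order of $\mathcal S'$, because the symbol of $\mathcal O$ is generically invertible. The degree $n$ symbol of $\mathcal S$ then preserves $V$. Let $s$ be its restriction to $V$, and write
$$sY_\pm=s_{\pm\pm}Y_\pm+s_{\mp\pm}Y_\mp.$$
The restricted symbol $\ell$ of $L$ satisfies $\ell Y_\pm=\pm\lambda Y_\pm$.

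**Lemma 5.1.** *If $s=0$, then $\mathcal S$ is equivalent to an operator of order less than $n$. In general,*
$$\dot s_{\pm\pm}=0,\qquad \dot s_{\mp\pm}=\mp\chi\,s_{\mp\pm},\qquad \chi=\frac{\lambda Mc}{q^2}\Big(\frac{z_r}{cz_r+2q^2E}-\frac{z_w}{cz_w-2q^2E}\Big). \tag{5.3}$$

*Proof.* Fix generic $E,b,\lambda$. The two signs of $p_r$ give two independent columns $R_+$, since these are eigenvectors of $u^{-1}(\lambda+k)$ with different eigenvalues $z_r$. The same holds for $\Theta_+$. So the four matrices $Y_+$ form a basis. If $s=0$, the degree $n$ part of the sum in (3.4) annihilates this basis and therefore vanishes.

For the second claim, take a local function $I(x)$ such that $dI$ is null with fixed generic $E,b,Q$. Call $y=f_+Y_++f_-Y_-$ an *amplitude* if
$$\mathcal O\big(e^{I/\varepsilon}(y+\varepsilon y_1)\big)=O(\varepsilon)\,e^{I/\varepsilon}$$
for some $y_1$. The identity $\mathcal{OS}=\mathcal S'\mathcal O$ shows that $s$ maps amplitudes to amplitudes.

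The amplitude condition says that $\mathcal Oy$ lies in the image of the symbol, which is spanned by $R_+\Theta_-$ and $R_-\Theta_+$. Taking the components of $\mathcal Oy$ along $Y_\pm$ gives
$$\pm(q^2/\lambda)\dot f_\pm+(a_\pm+\tilde a_\pm)f_\pm=0 .$$
Here $a_\pm$ is the $R_\pm$ component of $uR_\pm'+2u'R_\pm$, and $\tilde a_\pm$ is the $\Theta_\pm$ component of $\Theta_\pm'v+2\Theta_\pm v'$. Derivatives are taken at fixed $E,b,Q$.

Let $\mathsf R$ be the matrix with columns $R_\pm$. Since $\operatorname{tr}u'=0$, we have $a_++a_-=\operatorname{tr}(u\,\mathsf R'\mathsf R^{-1})$. Put $u_{11}=Mr-q^2$ and $d=cz_r+2q^2E$. By (5.2), the first row of $\mathsf R'\mathsf R^{-1}$ is zero and the second is $\big((u_{11}z_r)'/d,\ -d'/d\big)$. Therefore
$$a_++a_-=-\frac{c\,(u_{11}z_r)'}{d}+\frac{u_{11}d'}{d}=-\frac{Mcz_r}{d}.$$
In the same way, $\tilde a_++\tilde a_-=Mcz_w/(cz_w-2q^2E)$. Hence the logarithmic derivative of $f_+/f_-$ along rays is $\chi$, and (5.3) follows. ∎

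Call a field $s$ of endomorphisms of $V$ *parallel of degree $n$* if it is smooth in $x$, holomorphic and homogeneous of degree $n$ in $p$, and satisfies (5.3). The scalar ones are the *first integrals*, that is, the polynomials on the null cone that are constant along rays.

**Lemma 5.2.** *The germs of parallel fields of degree $n$ form a finite dimensional space. Each is analytic and continues along every path in $\mathcal B$.*

*Proof.* Such an $s$ is a section of a holomorphic vector bundle of finite rank over $\mathcal B$. Equation (5.3), imposed for generic $p$, is a linear first order system for this section. Its symbol at a complex covector $\eta\ne0$ multiplies $s(p)$ by $\eta_\mu\dot x^\mu(p)$. This map is injective, because the null cone is irreducible and lies in no hyperplane. By the Noetherian property, finitely many $p$ suffice near each point.

A linear system whose symbol is injective at all nonzero complex covectors is of finite type [20]: all derivatives of some order are linear combinations, with holomorphic coefficients, of lower ones. A finite jet of $s$ thus satisfies a linear ordinary differential equation along every path, which gives the claims. ∎

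**Lemma 5.3.** *Let $s$ be parallel and independent of $t,\varphi$. Then $s_{+-}=s_{-+}=0$. If $s$ is scalar, it is a polynomial in $E,b,Q$.*

*Proof.* For generic $E,b,Q$, the first two equations in (5.1) define elliptic curves $C_r$ and $C_w$. The rays project to the orbits of a constant vector field on the compact torus $C_r\times C_w$.

Call *boundary curves* the curves in this torus on which $X$, $W$, $\zeta$ or $\bar\zeta$ vanishes, or $r$ or $w$ is infinite. The orbits cross each of them transversally at generic points. For $\zeta\bar\zeta=0$ this follows from $\dot r^2-\dot w^2=Q(X-W)$, which holds there. The poles of $\chi$ lie where $z_r=-2q^2E/c$ or $z_w=2q^2E/c$. At infinity $z_r\in\{0,2E\}$ and $z_w\in\{0,-2E\}$, and at $X=0$ or $W=0$ these functions are infinite or depend on $Q$. As $M\ne0$, it follows that $\chi$ is holomorphic at generic points of every boundary curve.

The fundamental group of $\mathcal B$ is generated by small loops about the components of $XW\Sigma=0$. For an open set of covectors, the $(r,w)$ projection of such a loop can be traced along a ray. By (5.3), $s$ returns to its initial value for these covectors, and hence for all. So $s$ is single valued on $\mathcal B$.

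Its components are therefore meromorphic on the torus minus the boundary curves. By (5.3) they extend holomorphically across generic points of those curves. By Hartogs' theorem they extend meromorphically to the torus, with no poles other than those caused by the frame (5.2).

The function $cz_r+2q^2E$ has two simple zeros $P_\pm$ on $C_r$, at which $(Mr-q^2)z_r=\pm\lambda$. The column $R_\mp$ has a simple pole at $P_\pm$, while $R_\pm$ is regular there. Thus, on a generic curve $C_r\times\{\text{point}\}$, the function $s_{-+}$ has at most one simple pole, at $P_-$, and it vanishes at $P_+$. An elliptic function with at most one simple pole is constant, so $s_{-+}=0$. Likewise $s_{+-}=0$.

A scalar $s$ is holomorphic on the torus, hence constant on it. At fixed $x$ it is then a polynomial on the null cone that is even in $p_r$ and in $p_w$. So it is a polynomial in $E,b,Q$, and its coefficients do not depend on $x$. ∎

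### B. First integrals

**Proposition 5.4.** *Every first integral is a polynomial in $E,b,Q$.*

*Proof.* By Lemma 5.3 it suffices to show that $\partial_t$ and $\partial_\varphi$ act as zero on the finite dimensional space of first integrals of a given degree.

*Step 1: the eigenvalues are zero.* Let $\mathcal F\neq0$ satisfy $\partial_t\mathcal F=\alpha_1\mathcal F$ and $\partial_\varphi\mathcal F=\alpha_2\mathcal F$. Its image $\mathcal F^-$ under $(t,\varphi)\mapsto(-t,-\varphi)$ is a first integral with the opposite eigenvalues. Its derivative $\mathcal F_1$ along the Hamiltonian flow of $Q_r/2$ is a first integral with the same eigenvalues.

By Lemma 5.3, $\mathcal F\mathcal F^-$ and $\mathcal F_1\mathcal F^-$ are polynomials in $E,b,Q$. Hence $\mathcal F_1=\vartheta\mathcal F$, where $\vartheta(E,b,Q)$ is rational and homogeneous of degree one in $p$. Put $K_\alpha(r)=\alpha_1(r^2+a^2)+a\alpha_2$. Integrating at fixed $t,w,\varphi,E,b,Q$ between nearby radii gives
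$$\frac{\mathcal F(r_1)}{\mathcal F(r_0)}=\exp\int_{r_0}^{r_1}\Big(\vartheta+\frac{KK_\alpha}{X}\Big)\frac{dr}{\sqrt{K^2+QX}} . \tag{5.4}$$
The left side is an algebraic function of $E,b,Q$. At a generic pole of $\vartheta$, the right side would have an essential singularity for suitable $r_0,r_1$. So $\vartheta$ is a polynomial, and by homogeneity $\vartheta=\vartheta_1E+\vartheta_2b$.

Set $E=1$ and $b=-y^2$. At $Q=0$, the derivatives of the logarithm of (5.4) with respect to $y$ and $Q$ must be algebraic in $y$. The function
$$\mathcal L(y)=\log\frac{(r_1-y)(r_0+y)}{(r_1+y)(r_0-y)}$$
is not algebraic. At $Q=0$ the integral in (5.4) is $\vartheta\mathcal L/2y$ plus a constant. Hence $(\vartheta_1-\vartheta_2y^2)/y$ is constant, which forces $\vartheta=0$.

The $Q$ derivative at $Q=0$ is now
$$-\frac12\int_{r_0}^{r_1} \frac{K_\alpha\,dr}{(r^2-y^2)^2}.$$
It contains $\mathcal L$ with coefficient $-(\alpha_1y^2-\alpha_1a^2-a\alpha_2)/8y^3$. This must vanish for all $y$, so $\alpha_1=\alpha_2=0$.

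*Step 2: there is no nilpotent part.* Otherwise some first integral has the form $\mathcal F=t\mathcal F_t+\varphi\mathcal F_\varphi+\mathcal F_0$. Here $\mathcal F_0$ is independent of $t,\varphi$, and by Lemma 5.3 the coefficients $\mathcal F_t,\mathcal F_\varphi$ are polynomials in $E,b,Q$, not both zero.

Trace a small loop about a root $r_h$ of $X$ along a ray. There $K/\dot r=\pm1+O(X)$, so by (5.1) the coordinates $(t,\varphi)$ change by $\mp\nu$, where
$$\nu=2\pi i\operatorname{Res}_{r_h}\frac{(r^2+a^2,\ a)}{X}.$$
Both signs occur on open sets of covectors. The continuation of $\mathcal F$ around the loop, at fixed $t,\varphi$, is again a polynomial on the irreducible null cone. It must therefore equal both $\mathcal F+\nu\cdot(\mathcal F_t,\mathcal F_\varphi)$ and $\mathcal F-\nu\cdot(\mathcal F_t,\mathcal F_\varphi)$. Thus $\nu\cdot(\mathcal F_t,\mathcal F_\varphi)=0$.

Summing over the roots of $X$ gives $2M\mathcal F_t=0$. The same argument at the root $w=ia$ of $W$, where $\nu$ is a nonzero multiple of $(0,1)$, gives $\mathcal F_\varphi=0$. This is a contradiction. ∎

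### C. Proof of Theorem 2.3

We first show that every parallel field commutes with $\ell$. If not, its commutator with $\ell$ is a nonzero parallel field with zero diagonal entries. Such fields of a given degree form a finite dimensional space invariant under $\partial_t$ and $\partial_\varphi$. Choose a joint eigenvector $s$ in it.

Suppose $\det s=0$. Then the kernel of $s$ is an eigenline of $\ell$ depending rationally on $p$, so $\lambda$ is rational on the null cone. Since $\lambda^2$ is a polynomial and the cone is normal, $\lambda$ is a first integral of degree one. By Proposition 5.4 it is linear in $E,b$. This contradicts $\lambda^2=q^2Q+k^2$.

So $\det s$ is a nonzero first integral. By Proposition 5.4 it is independent of $t,\varphi$, and hence the eigenvalues of $\partial_t,\partial_\varphi$ on $s$ vanish. Lemma 5.3 now gives $s=0$, a contradiction.

Let $s$ be the restricted symbol of a symmetry operator of order $n$. It is parallel by Lemma 5.1, so it commutes with $\ell$, and
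$$s=\tfrac12\operatorname{tr}s+\frac{\operatorname{tr}(\ell s)}{2\lambda^2}\,\ell .$$
Both traces are first integrals, hence polynomials in $E,b,Q$. Where $\lambda=0$ the map $\ell$ is nilpotent and commutes with $s$, so $\operatorname{tr}(\ell s)=0$ there. Thus $\operatorname{tr}(\ell s)$ is divisible by the irreducible polynomial $\lambda^2=q^2Q+k^2$.

Substituting $Q=(\ell^2-k^2)/q^2$, we see that $s$ is a polynomial in $E,b,\ell$. Subtract from $\mathcal S$ the corresponding polynomial in $\partial_t,\partial_\varphi,L$. By Lemma 5.1 the remainder is equivalent to a symmetry operator of lower order, and induction gives $P$ near each point. It is unique by Lemma 3.2, so it is the same throughout a connected open set. ∎

## VI. Classification of currents

*Proof of Theorem 2.4.* Integration by parts gives
$$-\mathcal O^\dagger Z=(D_rZ)u-Zu'-Zk+vD_wZ-v'Z+kZ,$$
$$\partial_\mu J^\mu(Z,Y)=\operatorname{tr}(Z\,\mathcal OY)-\operatorname{tr}\big((\mathcal O^\dagger Z)Y\big). \tag{6.1}$$

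The matrix $Y^-$ satisfies (2.7) with the signs of $\partial_t,\partial_\varphi$ reversed. Taking adjugates reverses products and negates traceless matrices. So $y=\operatorname{adj}Y^-$ satisfies $\mathcal My=0$, where
$$\mathcal My=\Big(D_ry-\frac{2K_r}Xy\Big)u+2yu'+yk+v\Big(D_wy+\frac{2K_w}Wy\Big)+2v'y-ky .$$
The identities (3.2) give
$$-\mathcal O^\dagger(XW\,vyu)=XW\,v(\mathcal My)u.$$
Hence $\mathcal O^\dagger Z=0$. Since $P$ commutes with $\mathcal O$, part (i) follows from (6.1).

For part (ii), let $j^\mu$ be a bilinear conserved current. The equations $\mathcal OY=0$ and $\mathcal O^\dagger Z=0$ can be solved for the $r$ derivatives. For such systems every conserved current is equivalent to one in characteristic form, and it is trivial exactly when its characteristic vanishes on solutions [21, §4.3]. We may thus assume
$$\partial_\mu j^\mu=\operatorname{tr}\big((\mathcal S_1Z)\,\mathcal OY\big)-\operatorname{tr}\big((\mathcal O^\dagger Z)\,\mathcal SY\big)$$
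with linear differential operators $\mathcal S,\mathcal S_1$.

The right side is a total divergence for all $Z,Y$, so $\mathcal{OS}=\mathcal S_1^\dagger\mathcal O$. By Theorem 2.3, $\mathcal S=P+\mathcal S''\mathcal O$, and then $\mathcal S_1^\dagger=P+\mathcal O\mathcal S''$. On solutions, $j^\mu$ and $J^\mu(Z,PY)$ therefore have the same characteristic, so they are equivalent.

Finally, if $J^\mu(Z,PY)$ is trivial, then $PY=0$ for all solutions. The separated solutions then give $P=0$. ∎

## VII. Concluding Remarks

The coupling of electromagnetic and gravitational waves by a rotating charged black hole does not destroy the hidden symmetry of the background. The separation comes from the factorizations $u^2=q^2X$ and $v^2=q^2W$. In the geometric optics limit, the eigenvectors $Y_\pm$ of the new symmetry are two mixtures of the fields that propagate along every generic ray without converting into each other. The currents of Theorem 2.4 pair two curvature fields of the same duality type, as do the chiral currents of [1].

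The classification has the following limits. It is proved for $\Lambda=0$, whereas the separation holds for all parameters satisfying (2.2). It concerns the gauge invariant system (2.1) and its adjoint. We have not classified operators on the perturbed metric and potential themselves, nor currents that are quadratic in $Y$ alone or involve its complex conjugate.

The completeness statement in Corollary 2.2 is local. We have not proved completeness of the regular angular eigenfunctions, or mode stability. Both can now be studied through the ordinary differential equations (2.8).
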